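\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\BB{\mathbb{B}}
\def\OO{\mathcal{O}}
\def\dd{\mathrm{d}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Integral monodromy and ideal classes]{The integral monodromy of an isolated singularity need not be conjugate to its inverse}
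\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Integral monodromy, stably right equivalence, Steinitz class, Newton nondegeneracy}
\subjclass[2020]{32S40, 32S55, 14B05, 11R29}

\begin{abstract}
The integral monodromy of an isolated hypersurface singularity with a real equation is a product of two involutions. A'Campo proved the same over the rationals for all complex singularities and asked whether it holds over the integers. We show that the answer is negative in any number $N\ge3$ of variables: the integral monodromy need not even be conjugate to its inverse. The obstruction is an ideal class of a cyclotomic field which depends only on the stably right equivalence class of the singularity. Moreover, every ideal class of every cyclotomic field is the norm of such an invariant. An application is an explicit surface singularity, no stabilisation of which is topologically equivalent to a Newton nondegenerate singularity. This strengthens the recent solution of a problem of Arnold by McLean and Smith.
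\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The monodromy of the Milnor fibration is one of the basic invariants of a critical point of a holomorphic function \cite{MilnorSing}. With rational coefficients it is accessible through resolutions and Hodge theory. Much less is known about its conjugacy class over the integers.

In this paper a {\em singularity} is a holomorphic germ $g\colon(\C^N,0)\to(\C,0)$ with an isolated critical point. We write $M_g$ for its Milnor fibre, $H_g=\tilde H_{N-1}(M_g;\Z)$ for its Milnor lattice, and $h_g\colon H_g\to H_g$ for its {\em integral monodromy}. We are concerned with the following symmetry.

\begin{definition}[reversibility and strong invertibility]
An element $h$ of a group is {\em reversible} if $bhb^{-1}=h^{-1}$ for some element $b$ of the group. It is {\em strongly invertible} if $b$ can be chosen with $b^2=1$ or, equivalently, if $h$ is a product of two involutions.
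\end{definition}

If $g$ has real coefficients, complex conjugation supplies such a $b$. The following is known.

\begin{theorem}[\cite{GZ,ACampo}]\label{thm:known}
The integral monodromy of a singularity is strongly invertible if the singularity has real coefficients or if $N=2$. The rational monodromy of every singularity is strongly invertible.
\end{theorem}

In the introduction of \cite{ACampo}, A'Campo asks whether the integral monodromy of every complex hypersurface singularity is strongly invertible. He also states the expectation that the geometric monodromy, as a mapping class of $M_g$, is in general not. The question is posed again in \cite[Problem 8.8]{Artal}, and the expectation is repeated in \cite{ACampoPortilla}. These sources discuss singularities which have no real equation (see also \cite{Teissier}), but the lack of a real equation does not by itself restrict the monodromy. We answer the question and confirm the expectation.

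\begin{theorem}\label{thm:main}
For every $N\ge3$ there exists a singularity in $N$ variables whose integral monodromy is not reversible. In particular, neither its integral nor its geometric monodromy is strongly invertible.
\end{theorem}

The bound on $N$ is sharp by Theorem \ref{thm:known}. Throughout, $\zeta_k=e^{2\pi i/k}$ and $\OO_k=\Z[\zeta_k]$, and $\Phi_k$ is the $k$-th cyclotomic polynomial.

\begin{example}\label{ex:main}
Let $J$ be the set of the eleven nonzero squares modulo $23$ and put
\[
A(\xi)=\prod_{j\in J}(\xi-\zeta_{23}^j),\qquad B(\xi)=\frac{\xi^{23}-1}{A(\xi)}.
\]
Let $\Delta(u,v,w)$ be the form of degree $12$ which defines the plane curve parametrised by $\xi\mapsto[A(\xi):B(\xi):1]$. Consider
\begin{equation}\label{eq:example}
f(u,v,w)=w^{42}(uv+w^2)^2\,\Delta^{23}\,\ell^{23}+G .
\end{equation}
Here $\ell$ is any linear form transversal to the curve $w(uv+w^2)\Delta=0$, and $G$ is any form of degree $346$ transversal to the curve $w(uv+w^2)\Delta\ell=0$ (Definition \ref{def:transversal}). All coefficients can be chosen in $\Q(\sqrt{-23})$. We will show that $f$ has an isolated critical point and that the $\OO_{69}$-module $\ker\Phi_{69}(h_f)$ is not isomorphic to its complex conjugate. Therefore $h_f$ is not reversible.
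\end{example}

The module in the example is detected by its Steinitz class. For a singularity $g$ in three variables we denote the Steinitz class of $\ker\Phi_m(h_g)$ by $\st_m(g)\in\Cl(\OO_m)$. Up to taking a norm, these classes can be prescribed freely. Below, $f^\tau$ is obtained by applying $\tau$ to the coefficients of $f$.

\begin{theorem}\label{thm:realisation}
Let $n\ge3$ and $\mathfrak c\in\Cl(\OO_n)$. There exist a prime $p\nmid n$ and a singularity $f\in\overline\Q[u,v,w]$ such that
\[
\Nm_{\Q(\zeta_{np})/\Q(\zeta_n)}\st_{np}(f^\tau)=\tau(\mathfrak c)\qquad\text{for all }\tau\in\Gal(\overline\Q/\Q).
\]
\end{theorem}

Stabilisation also appears in Offen's correspondence between Lagrangian intersections and function germs \cite{Offen}. There the intrinsic object is the stably right equivalence class of a germ, while the nondegenerate quadratic part is auxiliary and can be changed at will. In this paper, stabilisation occurs in two places. First, $\st_m$ is defined on stably right equivalence classes, so one computation serves in all dimensions. Second, the examples are built from the one-variable germ $\xi^n$ by adding the quadratic form $-uv$. This leaves the Milnor lattice unchanged, but turns the Milnor fibre from $n$ points into a surface. On that surface the vanishing cohomology classes are represented by algebraic curves, and these curves become components of the tangent cone of $f$.

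Two difficulties have to be overcome.
\begin{itemize}
\item
The Milnor lattice of $f$ is far too large to be computed. We show that, under a condition on multiplicities, $\ker\Phi_m(h_f)$ is exactly a twisted homology group of the complement of the projectivised tangent cone. An identification up to finite index would lose the ideal class.
\item
The curves coming from $\xi^n-uv$ violate that condition for $m=n$, and they only lead to principal ideals of $\OO_n$. Passing to $m=np$ removes both defects, because the prime $p$ cuts a factor out of the principal ideal.
\end{itemize}

Several ingredients have predecessors. Ideal classes were introduced into knot theory by Fox and Smythe \cite{FoxSmythe}; see also Kearton's noninvertible knots \cite{Kearton}. Serre \cite{Serre} used the class group of $\Q(\sqrt{-23})$ and modules over $\OO_{23}$ to distinguish conjugate projective varieties. With coefficients in a field, the comparison of a singularity with its tangent cone is classical \cite{Siersma,GLM,Artal}, and the test case proposed in \cite{ACampo} also has a non-reduced tangent cone. Curves which split in a cyclic cover are a standard tool in the study of Zariski pairs \cite{ACT}. The passage from a factorisation $AB$ to a curve on the stabilised surface is an instance of Kn\"orrer's construction \cite{Knoerrer}.

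Our results also bear on Arnold's question whether every singularity is stably right equivalent to a Newton nondegenerate one \cite[Problems 1975-3, 1976-8]{Arnold}. Stevens \cite{Stevens} conjectured a negative answer, which McLean and Smith \cite{McLeanSmith} have recently proved. Theirs is an existence proof based on a very general abelian variety of dimension at least $16$, and their Hodge-theoretic obstruction concerns changes of coordinates. We obtain an explicit example in three variables, with an obstruction that survives homeomorphisms. Call two singularities {\em stably topologically equivalent} if, after nondegenerate quadratic forms in new variables have been added, a germ of a homeomorphism of the ambient space carries one zero set to the other.

\begin{theorem}\label{thm:newton}
Let $g$ be a singularity which is stably topologically equivalent to the singularity \eqref{eq:example}. Then the Taylor coefficients of $g$ are not all real, and the Milnor number of $g$ is strictly larger than its Newton number. In particular, $g$ is Newton degenerate.
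\end{theorem}

In Section \ref{sec:classes} we introduce the invariants $\st_m$. In Section \ref{sec:cone} we express them through the tangent cone, and in Section \ref{sec:curves} we evaluate them for tangent cones built from $\xi^n-uv$. In Section \ref{sec:conclusion} we deduce Theorems \ref{thm:main}, \ref{thm:realisation} and \ref{thm:newton} and give an application to Galois conjugate singularities.

\section{Stably right equivalence and ideal classes}\label{sec:classes}

Homology has integer coefficients unless stated otherwise.

\begin{definition}[stably right equivalence]
Two singularities are {\em stably right equivalent} if they differ by a biholomorphic change of coordinates after nondegenerate quadratic forms in new variables have been added to them.
\end{definition}

For a singularity $g$ in $N$ variables put $T_g=(-1)^{N-1}h_g$. Thus $T_g=h_g$ for $N=3$, and $T_g$ is reversible if and only if $h_g$ is.

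\begin{lemma}\label{lem:stable}
The isomorphism class of the pair $(H_g,T_g)$ depends only on the stably right equivalence class of $g$.
\end{lemma}

\begin{proof}
A nondegenerate complex quadratic form is a sum of squares. By the theorem of Sebastiani and Thom \cite{ST}, the pair $(H_{g+z^2},h_{g+z^2})$ is the tensor product of $(H_g,h_g)$ and $(H_{z^2},h_{z^2})=(\Z,-1)$.
\end{proof}

Recall that a nonzero finitely generated torsion-free $\OO_m$-module is projective and isomorphic to $\OO_m^{r-1}\oplus\mathfrak b$ for a nonzero ideal $\mathfrak b$. The class $[\mathfrak b]\in\Cl(\OO_m)$ is an invariant of the module, its {\em Steinitz class}. It is multiplicative in direct sums, and the zero module is given the trivial class. For a $\Z[t]$-module $V$ we write $V[\Phi_m]$ for the kernel of $\Phi_m(t)$. This is an $\OO_m$-module on which $\zeta_m$ acts as $t$.

\begin{definition}[ideal classes of a singularity]
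Let $t$ act on $H_g$ as $T_g$. We define $\st_m(g)\in\Cl(\OO_m)$ to be the Steinitz class of $H_g[\Phi_m]$.
\end{definition}

By Lemma \ref{lem:stable}, $\st_m$ is constant on stably right equivalence classes.

\begin{lemma}\label{lem:conjugate}
If $(H_g,T_g)\cong(H_{g'},T_{g'}^{-1})$ then $\st_m(g)=\overline{\st_m(g')}$. In particular, if $h_g$ is reversible then $\st_m(g)$ is fixed by complex conjugation for every $m$.
\end{lemma}

\begin{proof}
The polynomials $\Phi_m(t)$ and $\Phi_m(t^{-1})$ differ by a unit of $\Z[t^{\pm1}]$. The given isomorphism therefore maps $H_g[\Phi_m]$ onto $H_{g'}[\Phi_m]$, and it is semilinear with respect to $\zeta_m\mapsto\zeta_m^{-1}$.
\end{proof}

\begin{lemma}[topological invariance]\label{lem:topological}
Let $g$ be a singularity in at least three variables and let $g'$ be stably topologically equivalent to $g$. Then $(H_g,T_g)$ is isomorphic to $(H_{g'},T_{g'})$ or to $(H_{g'},T_{g'}^{-1})$.
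\end{lemma}

\begin{proof}
This is standard. By Lemma \ref{lem:stable} we may assume that a germ of a homeomorphism of $(\C^N,0)$, $N\ge3$, maps $g^{-1}(0)$ to $g'^{-1}(0)$. By the conic structure of the zero sets, their complements in small balls are homotopy equivalent. The complement of $g^{-1}(0)$ has the homotopy type of the total space of the Milnor fibration, and $M_g$ is simply connected \cite{MilnorSing}. Hence its fundamental group is infinite cyclic, the $(N-1)$-st homology group of its universal cover is $H_g$, and the two generators act as $h_g^{\pm1}$. The same holds for $g'$.
\end{proof}

\section{Singularities with a non-reduced tangent cone}\label{sec:cone}

Let $F\in\C[u,v,w]$ be a form of degree $d\ge2$, possibly with multiple factors. Let $C\subset\PP^2$ be the reduced curve $F=0$ and put
\[
U=\PP^2\setminus C,\qquad M_F=\{x\in\C^3\mid F(x)=1\}.
\]
The monodromy of the fibration $F\colon\C^3\setminus F^{-1}(0)\to\C^\ast$ is $t\colon x\mapsto\zeta_dx$. It generates the deck group of the $d$-fold covering $\kappa\colon M_F\to U$. For a module $V$ over $\Z[t]/(t^d-1)$ we write
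\[
H_\ast(U;V)=H_\ast\big(\mathcal C_\ast(M_F)\otimes_{\Z[t]/(t^d-1)}V\big),
\]
where $\mathcal C_\ast$ denotes chains. This is homology with local coefficients. A meridian of a component of $C$ which has multiplicity $a$ in $F$ acts on $V$ as $t^{\pm a}$.

\begin{definition}[transversal form]\label{def:transversal}
A form $G$ is {\em transversal} to a reduced plane curve if it vanishes at no singular point of the curve and its restriction to the smooth part has only simple zeros.
\end{definition}

General forms of any degree have this property. In this section we fix a form $G$ of degree $d+1$ transversal to $C$ and put $f=F+G$.

\begin{lemma}\label{lem:isolated}
The origin is an isolated critical point of $f$.
\end{lemma}

\begin{proof}
All critical points close to $0$ lie on $f^{-1}(0)$. Let $x\ne0$ be such a point. Euler's identity gives $d\cdot F(x)+(d+1)G(x)=0$, so $F(x)=G(x)=0$. If $F_{\mathrm{red}}$ is the reduced equation of $C$, then $\dd F|_x$ is a multiple of $\dd F_{\mathrm{red}}|_x$. By transversality $\dd G|_x$ is not. This contradicts $\dd f|_x=0$.
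\end{proof}

\begin{lemma}\label{lem:primitive}
There is an injective homomorphism $H_2(M_F)\to H_f$ which intertwines $t$ with $h_f$ and has a torsion-free cokernel.
\end{lemma}

\begin{proof}
Let $\BB_r$ denote the closed ball of radius $r$ about $0$. The function $|x|^2$ has finitely many critical values on $M_F$. For large $r$, therefore, $M_F\cap\BB_r$ is a deformation retract of $M_F$, and all fibres $F^{-1}(e^{i\theta})=e^{i\theta/d}M_F$ are transversal to $\partial\BB_r$. Fix such an $r$. By Ehresmann's theorem the manifolds
\[
\{x\in\BB_r\mid F(x)+\lambda G(x)=e^{i\theta}\}
\]
form a bundle over the circle whose isomorphism class does not depend on the small parameter $\lambda\ge0$.

We have $f(\lambda x)=\lambda^d(F(x)+\lambda G(x))$. Let $\BB_\epsilon$ be a Milnor ball for $f$. For small $\lambda>0$ the map $x\mapsto\lambda x$ thus embeds the above bundle into the Milnor fibration of $f$ over the circle of radius $\lambda^d$. On fibres we obtain the inclusion
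\[
M'=f^{-1}(\lambda^d)\cap\BB_{\lambda r}\ \subset\ f^{-1}(\lambda^d)\cap\BB_\epsilon=M_f .
\]
The induced map $H_2(M_F)\cong H_2(M')\to H_f$ commutes with the monodromies.

The function $|x|^2$ is strictly plurisubharmonic on $M_f$, and $(\lambda r)^2$ and $\epsilon^2$ are regular values. After a $C^2$-small perturbation between these levels, its critical points there are nondegenerate of index at most $2$; compare \cite[\S7]{MilnorMorse}. So $M_f$ is obtained from $M'$, up to homotopy, by attaching cells of dimension at most $2$. It follows that $H_3(M_f,M')=0$ and that $H_2(M_f,M')$ is free. The exact sequence of the pair gives the claim.
\end{proof}

\begin{definition}[$m$-admissible form]\label{def:admissible}
Let $m\ge2$. The form $F$ is {\em $m$-admissible} if $m\mid d$ and there is a composition $\pi\colon Y\to\PP^2$ of point blow-ups over singular points of $C$ such that the divisor $\pi^\ast\Div F$ has normal crossings and none of its components has a multiplicity divisible by $m$.
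\end{definition}

Normal crossings are meant in the local analytic sense, so components may have nodes.

\begin{proposition}\label{prop:comparison}
If $F$ is $m$-admissible then $H_f[\Phi_m]\cong H_2(M_F)[\Phi_m]$ as $\OO_m$-modules.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:primitive}, $H_2(M_F)[\Phi_m]$ is a submodule of $H_f[\Phi_m]$. The quotient embeds into $H_f/H_2(M_F)$ and is therefore torsion-free. So it suffices to show
\begin{equation}\label{eq:rank}
\rank_\Z H_f[\Phi_m]\le\rank_\Z H_2(M_F)[\Phi_m].
\end{equation}
We use the nearby cycle functor $\psi$ with complex coefficients \cite[\S4.2]{Dimca}. A subscript $(m)$ denotes the direct summand on which the eigenvalues of the monodromy are the primitive $m$-th roots of unity.

Consider the line bundle
\[
W=\{(y,x)\in Y\times\C^3\mid x\text{ lies on the line }\pi(y)\}
\]
over $Y$, the projection $\rho\colon W\to\C^3$, and the function $\tilde f=f\circ\rho$. The fibre $\rho^{-1}(0)$ is the zero section $Y$. As $\rho$ is a proper birational morphism of smooth varieties, the constant sheaf on $\C^3$ is a direct summand of $R\rho_\ast\C_W$. Nearby cycles commute with proper direct images. Hence $H^2(M_f;\C)_{(m)}$ is a direct summand of $H^2(Y;\mathcal K)$, where
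\[
\mathcal K=(\psi_{\tilde f}\C_W)_{(m)}\big|_Y .
\]

We claim that the stalks of $\mathcal K$ vanish on $\pi^{-1}(C)$. Let $y\in\pi^{-1}(C)$. In suitable coordinates $x_1,x_2$ on $Y$ centred at $y$, and with a fibre coordinate $s$, we have
\[
\tilde f=s^d\big(\varepsilon\,x_1^ax_2^b+s\,\gamma\big),\qquad a\ge1,\quad b\ge0,\quad m\nmid a .
\]
Here $\varepsilon(x_1,x_2)$ is a unit and $\gamma(x_1,x_2)$ represents $\pi^\ast G$. If $\gamma(y)\ne0$, we absorb $\gamma$ into $s$ and then the remaining unit into $x_1$. If $\gamma(y)=0$, transversality shows that $b=0$ and that we can take $x_2=\gamma$, and we absorb $\varepsilon$ into $x_1$. This yields
\[
\tilde f=s^d(x_1^ax_2^b+s)\qquad\text{or}\qquad\tilde f=s^d(x_1^a+sx_2).
\]
In both cases the flow
\[
(x_1,x_2,s)\mapsto\big(e^{i\theta/(a(d+1))}x_1,\ x_2,\ e^{i\theta/(d+1)}s\big)
\]
preserves balls about the origin and multiplies $\tilde f$ by $e^{i\theta}$. At $\theta=2\pi$ it gives the local monodromy, whose order therefore divides $a(d+1)$. Since $m\mid d$ and $m\nmid a$, this number is not divisible by $m$. So no primitive $m$-th root of unity is an eigenvalue, and the claim follows.

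We conclude that $H^2(Y;\mathcal K)=H^2_c(U;\mathcal K)$. Near $U\subset W$ the function $G/F$ is holomorphic, and it vanishes on $U$. The map $x\mapsto(1+G(x)/F(x))^{1/d}x$ is thus a biholomorphism of neighbourhoods of $U$ in $W$. It fixes $U$ pointwise and pulls $F\circ\rho$ back to $\tilde f$. The nearby cycles of $F\circ\rho$ along $U$ are $\kappa_\ast\C_{M_F}$, with the monodromy induced by $t$. Together with Poincar\'e duality this gives
\[
H^2(Y;\mathcal K)\cong H^2_c(M_F;\C)_{(m)}\cong H_2(M_F;\C)_{(m)} .
\]
As $t$ has finite order, the dimension of this space is the right-hand side of \eqref{eq:rank}. The left-hand side is at most $\dim H^2(M_f;\C)_{(m)}$, which proves \eqref{eq:rank}.
\end{proof}

The ideal class can now be read off from a first homology group.

\begin{proposition}\label{prop:steinitz}
Let $F$ be $m$-admissible. Assume that $H_0(U;\OO_m)=0$ and that $H_1(U;\OO_m)\cong\OO_m/\mathfrak a$ for a nonzero ideal $\mathfrak a$. Then $\st_m(f)=[\mathfrak a]^{-1}$.
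\end{proposition}

\begin{proof}
The smooth affine surface $U$ has the homotopy type of a finite CW complex of dimension at most $2$. We may therefore replace $\mathcal C_\ast(M_F)$ by a complex $\mathcal C_2\to\mathcal C_1\to\mathcal C_0$ of finitely generated free $\Z[t]/(t^d-1)$-modules. Put $\mathcal D_\ast=\mathcal C_\ast\otimes\OO_m$. Multiplication by $(t^d-1)/\Phi_m(t)$ is an isomorphism of complexes $\mathcal D_\ast\to\mathcal C_\ast[\Phi_m]$. There are no chains in degree $3$, so Proposition \ref{prop:comparison} gives
\[
H_f[\Phi_m]\cong\ker(\mathcal C_2\to\mathcal C_1)[\Phi_m]\cong\ker(\mathcal D_2\to\mathcal D_1).
\]
Let $\mathcal B\subset\mathcal Z\subset\mathcal D_1$ be the boundaries and the cycles. Since $\mathcal D_1\to\mathcal D_0$ is onto, $\mathcal Z$ has trivial Steinitz class. Since $\mathcal Z/\mathcal B\cong\OO_m/\mathfrak a$, the top exterior power of $\mathcal B$ is $\mathfrak a$ times that of $\mathcal Z$, and $\mathcal B$ has Steinitz class $[\mathfrak a]$. The free module $\mathcal D_2$ is isomorphic to $H_f[\Phi_m]\oplus\mathcal B$, and the assertion follows.
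\end{proof}

\section{Curves on the Milnor fibre of a stabilised germ}\label{sec:curves}

Fix $n\ge3$. The Milnor fibre of the stabilisation $\xi^n-uv$ of $\xi^n$ is the smooth affine surface
\[
S=\{(\xi,u,v)\in\C^3\mid\xi^n-uv=1\}.
\]
It carries the automorphism $\sigma(\xi,u,v)=(\zeta_n\xi,u,v)$. The quotient by $\sigma$ is the $(u,v)$-plane, which we identify with the chart $w=1$ of $\PP^2$. The quotient map is branched along the affine part of the conic $Q=\{uv+w^2=0\}$. We write $L_\infty=\{w=0\}$. The surface $S$ contains the lines
\[
E_j=\{u=0,\ \xi=\zeta_n^j\},\qquad j\in\Z/n,
\]
and $\sigma E_j=E_{j+1}$.

If $Z\subset S$ is a closed algebraic curve with irreducible components $Z_i$, then $H_k(S,S\setminus Z)\cong H_c^{4-k}(Z)$. This gives the exact sequence
\begin{equation}\label{eq:meridians}
H_2(S)\to\bigoplus_i\Z\,[Z_i]\to H_1(S\setminus Z)\to H_1(S)\to0 .
\end{equation}
The first map is $\delta\mapsto\sum_i(\delta\cdot Z_i)[Z_i]$, and the second sends $[Z_i]$ to a meridian of $Z_i$.

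\begin{lemma}\label{lem:S}
We have $H_1(S)=0$. The vectors $(\delta\cdot E_j)_{j\in\Z/n}$ with $\delta\in H_2(S)$ are exactly the integer vectors with sum zero.
\end{lemma}

\begin{proof}
Apply \eqref{eq:meridians} to $Z=\bigcup_jE_j$. The functions $(u,\xi)$ identify $S\setminus Z$ with $\C^\ast\times\C$, and $u$ vanishes to first order along each $E_j$. So every $[E_j]$ is sent to the same generator of $H_1(S\setminus Z)\cong\Z$.
\end{proof}

The vectors with sum zero form the Milnor lattice of $\xi^n$. After stabilisation, linear forms on this lattice are thus given by intersecting with divisors.

\begin{definition}[curve of type $\alpha$]
Let $\alpha=\sum_j\alpha_jt^j\in\Z[t]/(t^n-1)$. An irreducible closed curve $\Gamma\subset S$ has {\em type $\alpha$} if the $n$ curves $\sigma^k\Gamma$ are distinct and the divisor $\Gamma+\sum_j\alpha_jE_j$ is principal.
\end{definition}

\begin{definition}[form of type $(\alpha,p)$]\label{def:type}
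Let $p$ be a prime with $p\nmid n$. Consider a form $F$ whose degree is divisible by $np$. Suppose that the irreducible components of the curve $F=0$ are $L_\infty,Q,D,L,P_1,\ldots,P_r$ with $r\ge0$, and let $a_X$ be the multiplicity of a component $X$ in $F$. We say that $F$ has {\em type $(\alpha,p)$} if the following conditions hold.
\begin{enumerate}
\item $D$ is the closure of the image of a curve $\Gamma\subset S$ of type $\alpha$.
\item $L$ is a line transversal to the union of the other components.
\item Each of $L,P_1,\ldots,P_r$ crosses $Q$ transversally at one of its smooth points outside $L_\infty$.
\item $a_Q$ is prime to $n$, the numbers $a_D,a_L,a_{P_i}$ are divisible by $n$, and $a_L$ is not divisible by $p$.
\end{enumerate}
\end{definition}

We will use the following theorem of Oka and Sakamoto.

\begin{lemma}[\cite{OkaSakamoto}]\label{lem:OS}
If two algebraic curves $C_1,C_2\subset\C^2$ of degrees $d_1,d_2$ meet in exactly $d_1d_2$ distinct points, then the inclusions induce an isomorphism
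\[
\pi_1(\C^2\setminus(C_1\cup C_2))\cong\pi_1(\C^2\setminus C_1)\times\pi_1(\C^2\setminus C_2).
\]
\end{lemma}

\begin{proposition}\label{prop:H1}
Let $F$ have type $(\alpha,p)$, and put $m=np$ and $a=a_Q$. Then $H_0(U;\OO_m)=0$ and
\[
H_1(U;\OO_m)\cong\OO_m/\big(1-\zeta_p,\ \alpha(\zeta_n^a)\big).
\]
\end{proposition}

\begin{proof}
Since $\OO_m\cong\OO_n[x]/(\Phi_p(x))$ with $x=\zeta_p$, we have
\begin{equation}\label{eq:R}
R\coloneqq\OO_m/(1-\zeta_p)=\OO_n/(p).
\end{equation}
The image of $t=\zeta_m$ in $R$ satisfies $t^n=1$ and $t^p=\zeta_n$. Hence $R=\FF_p[t]/(\Phi_n(t))$. This is a direct factor of $\FF_p[t]/(t^n-1)$. It is a product of fields, in each of which $t$ has order exactly $n$. In particular $t^{\pm a}-1$ is a unit of $R$.

{\em Step 1: reduction to coefficients in $R$.}
Let $C'$ be the union of the components of $C$ other than $L$. Take a general line $L'$ and apply Lemma \ref{lem:OS} to $C'$ and $L$ in the affine plane $\PP^2\setminus L'$. A generator of the second factor, which is infinite cyclic, gives a central element of $\pi_1(U\setminus L')$ homologous to a meridian of $L$. As $\pi_1(U\setminus L')\to\pi_1(U)$ is onto, its image in $\pi_1(U)$ is central. This element acts on $\OO_m$ by $\zeta_m^{\pm a_L}$, which is a primitive $p$-th root of unity by condition (4).

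In degrees $0$ and $1$ the homology of $U$ is the homology of $\pi_1(U)$, and the action of a central element on the coefficients induces the identity on group homology. Therefore $1-\zeta_p$ annihilates $H_0(U;\OO_m)$ and $H_1(U;\OO_m)$. The $R$-module $H_0(U;\OO_m)$ is also annihilated by the unit $t^a-1$, because of the meridian of $Q$. So it vanishes. The universal coefficient theorem now gives
\[
H_1(U;\OO_m)=H_1(U;\OO_m)\otimes_{\OO_m}R\cong H_1(U;R).
\]

{\em Step 2: passage to the surface $S$.}
Let $Z\subset S$ be the preimage of the affine part of $C$. By condition (4), $F(u,v,1)=(1+uv)^aP(u,v)^n$ for a polynomial $P$. For a point $\lambda\cdot(u,v,1)$ of $M_F$ the number $y=\lambda^{-d/n}/P(u,v)$ satisfies $y^n=(1+uv)^a$. As $a$ is prime to $n$, there is a unique $\xi$ with $\xi^n=1+uv$ and $\xi^a=y$. This identifies the $n$-fold coverings $M_F/\langle t^n\rangle$ and $S\setminus Z$ of $U$. The map $t$ multiplies $y$ by $\zeta_n^{-1}$, and $\sigma$ multiplies it by $\zeta_n^a$. Hence $\sigma=t^{-a}$. Since $R$ is flat over $\FF_p[t]/(t^n-1)$, we obtain
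\[
H_1(U;R)\cong H_1(S\setminus Z;\FF_p)\otimes_{\FF_p[t]/(t^n-1)}R\cong H_1(S\setminus Z)\otimes_{\Z[t]/(t^n-1)}R .
\]

{\em Step 3: generators and relations.}
By \eqref{eq:meridians} and Lemma \ref{lem:S}, $H_1(S\setminus Z)$ is the cokernel of the $\sigma$-equivariant map $H_2(S)\to\bigoplus_i\Z[Z_i]$. The preimage of $Q$ in $S$ is irreducible. So are the preimages of $L,P_1,\ldots,P_r$, because $1+uv$ has a simple zero on each of these curves by condition (3). The corresponding generators are fixed by $\sigma$. They vanish after tensoring with $R$, where $\sigma-1$ is a unit.

The remaining generators $[\sigma^k\Gamma]$ span a free $\Z[t]/(t^n-1)$-module with basis $[\Gamma]$. Let $\delta\in H_2(S)$ and $c_i=\delta\cdot E_i$. Principal divisors have intersection number zero with $\delta$, so $\delta\cdot\sigma^k\Gamma=-\sum_j\alpha_jc_{j+k}$. Therefore
\[
\sum_k(\delta\cdot\sigma^k\Gamma)[\sigma^k\Gamma]=-\alpha(\sigma^{-1})\Big(\sum_ic_i\sigma^i\Big)[\Gamma].
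\]
By Lemma \ref{lem:S} the elements $\sum_ic_i\sigma^i$ run through the ideal $(\sigma-1)$. It follows that
\[
H_1(U;R)\cong R/(\alpha(\sigma^{-1}))=R/(\alpha(t^a)).
\]
Finally, $\alpha(\zeta_n^a)=\alpha(t^{ap})=\alpha(t^a)^p$ in $R$. As $R$ is a product of fields, this element generates the same ideal as $\alpha(t^a)$.
\end{proof}

\begin{theorem}\label{thm:formula}
Let $F$ be an $np$-admissible form of type $(\alpha,p)$, and let $G$ be a form of degree $\deg F+1$ transversal to the reduced curve $F=0$. Then $F+G$ is a singularity, and in $\Cl(\OO_n)$ we have
\[
\Nm_{\Q(\zeta_{np})/\Q(\zeta_n)}\st_{np}(F+G)=\big[\big(p,\ \alpha(\zeta_n^{a_Q})\big)\big]^{-1}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:isolated} and Propositions \ref{prop:steinitz} and \ref{prop:H1}, $F+G$ is a singularity with $\st_{np}(F+G)=[\mathfrak a]^{-1}$, where $\mathfrak a=(1-\zeta_p,\alpha(\zeta_n^{a_Q}))$. By \eqref{eq:R} we have $\OO_{np}/\mathfrak a\cong\OO_n/(p,\alpha(\zeta_n^{a_Q}))$ as $\OO_n$-modules. So the norm of $\mathfrak a$ is $(p,\alpha(\zeta_n^{a_Q}))$.
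\end{proof}

It remains to find admissible forms of a given type. We first show that they always exist.

\begin{proposition}\label{prop:existence}
For every $\alpha$ and every prime $p\nmid n$ there exists an $np$-admissible form $F\in\overline\Q[u,v,w]$ of type $(\alpha,p)$ with $a_Q\equiv1\pmod n$.
\end{proposition}

\begin{proof}
All general choices below are made over $\overline\Q$. As $S$ is affine, the line bundle of the divisor $-\sum_j\alpha_jE_j$ is very ample, so finitely many of its sections embed $S$ into a projective space. By Bertini's theorem a general hyperplane section $\Gamma$ is smooth and irreducible. On the irreducible variety of pairs consisting of a point $x\in S$ and a hyperplane through $x$, it is a nonempty open condition that the hyperplane contains none of $\sigma x,\ldots,\sigma^{n-1}x$. Hence the translates of a general $\Gamma$ are distinct, and $\Gamma$ has type $\alpha$. Let $D\subset\PP^2$ be the closure of its image.

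Let $L$ be a general line and $C_0=L_\infty\cup Q\cup D\cup L$. Choose a composition $\pi\colon Y\to\PP^2$ of blow-ups over the non-nodal singular points of $C_0$ such that the reduced divisor $\Sigma=\pi^{-1}(C_0)$ has normal crossings. No point of $L$ is blown up. Choose a divisor $\Theta$ on $Y$ such that $p\Theta-\Sigma$ is very ample, and a general member $\tilde P$ of $|p\Theta-\Sigma|$. The curve $\tilde P$ is smooth and irreducible. It meets every component of $\Sigma$, and it meets $\Sigma$ transversally and only in smooth points. Put $P_1=\pi(\tilde P)$ and $C=C_0\cup P_1$. Then conditions (1)--(3) of Definition \ref{def:type} hold, and $\pi^{-1}(C)=\Sigma+\tilde P$ has normal crossings.

The divisor $\Sigma+\tilde P$ is linearly equivalent to $p\Theta$, and $C$ is its direct image. So $p$ divides $\deg C$, and the class of $\pi^\ast C-(\Sigma+\tilde P)$ lies in $p\Pic(Y)$. This difference is supported on the exceptional curves, whose classes form part of a basis of $\Pic(Y)$. Its coefficients are therefore divisible by $p$. In other words, all multiplicities of $\pi^\ast C$ are congruent to $1$ modulo $p$.

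By the Chinese remainder theorem there are positive integers $a_X\equiv1\pmod p$, one for each component $X$ of $C$, with
\[
a_Q\equiv1,\qquad a_{L_\infty}\equiv-2,\qquad a_D\equiv a_L\equiv a_{P_1}\equiv0\pmod n .
\]
Let $F$ be a form with divisor $\sum a_XX$. Its degree is divisible by $n$ and by $p$, so $F$ has type $(\alpha,p)$. Moreover $\pi^\ast\Div F\equiv\pi^\ast C\pmod p$, so $F$ is $np$-admissible.
\end{proof}

In Example \ref{ex:main} the auxiliary curve $P_1$ is not needed. To see this, we determine the singular points of the curve $\Delta=0$.

\begin{lemma}\label{lem:nodal}
Let $A,B$ be as in Example \ref{ex:main}, and let $D\subset\PP^2$ be the curve parametrised by $\xi\mapsto[A(\xi):B(\xi):1]$. Then $D$ has degree $12$, and the following holds.
\begin{enumerate}
\item $D$ meets $Q\setminus L_\infty$ in one point. There $D$ is smooth and the intersection multiplicity is $23$.
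\item $D$ meets $L_\infty$ only in $[0:1:0]$. There $D$ is smooth, the intersection multiplicity is $12$, and $Q$ is transversal to both curves.
\item All singular points of $D$ are ordinary nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_{23}$. Along the parametrisation we have $1+uv=\xi^{23}$. Moreover $A'(0)/A(0)=-\sum_{j\in J}\zeta^{-j}\ne0$. This gives (1). At $\xi=\infty$ the local coordinates $u/v=A/B$ and $w/v=1/B$ vanish to orders $1$ and $12$, while the tangent of $Q$ at $[0:1:0]$ is $u=0$. This gives (2).

For $\xi\ne0,\infty$ the function $1+uv$ has a nonzero derivative along the parametrisation, so all branches of $D$ are smooth. Two distinct parameters with the same image have the form $\xi$ and $\zeta^k\xi$ with $\xi\neq0$ and $23\nmid k$. Then $\xi$ is a root of the polynomial
\[
\Psi_k(\xi)=A(\zeta^k\xi)-A(\xi)
\]
of degree $11$. In particular the parametrisation is birational and $\deg D=12$. Parametrise the two branches by $s\mapsto(A,B)(s)$ and $s\mapsto(A,B)(\zeta^ks)$ near $s=\xi$. On both we have $1+uv=s^{23}$. If they are tangent, their velocity vectors are therefore equal, and $\xi$ is a multiple root of $\Psi_k$.

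We locate the roots of $\Psi_k$ $23$-adically. Fix an embedding of $\overline\Q$ into $\overline\Q_{23}$. The ring $\mathfrak o=\Z_{23}[\zeta]$ has the uniformiser $\varpi=\zeta-1$ and the residue field $\FF_{23}$, and $23\in\varpi^2\mathfrak o$. Substitute $\xi=1+\varpi x$. Then $A(\xi)=\varpi^{11}\hat A(x)$, where
\[
\hat A(x)=\prod_{j\in J}(x-x_j),\qquad x_j=\frac{\zeta^j-1}{\varpi}\equiv j+\varpi\,\frac{j(j-1)}2\pmod{\varpi^2}.
\]
Modulo $\varpi$ we have $\hat A(x)\equiv x^{11}-1$, and hence
\[
\varpi^{-11}\Psi_k(\xi)=\hat A(x_k+\zeta^kx)-\hat A(x)\equiv(x+k)^{11}-x^{11}.
\]
The right-hand side has the ten simple roots $k/(j-1)$, $j\in J\setminus\{1\}$, in $\FF_{23}$. By Hensel's lemma they lift to ten simple roots $x\in\mathfrak o$ with distinct residues. The eleventh root of $\Psi_k$ is $\xi=0$. So any two branches of $D$ through a point are transversal. Moreover, if $\xi=1+\varpi x$ and $\zeta^k\xi$ have the same image, then the residues $\bar x$ and $\bar x+k$ are either both in $J$ or both non-squares.

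Suppose that $\bar x=j$ and $j+k$ lie in $J$. Then $x_j$ is a root with residue $j$, so $\xi=\zeta^j$ and $A(\xi)=A(\zeta^k\xi)=0$. Differentiating $AB=\xi^{23}-1$ gives
\[
\xi A'(\xi)B(\xi)=23=\zeta^k\xi A'(\zeta^k\xi)B(\zeta^k\xi).
\]
Since $B(\xi)=B(\zeta^k\xi)$, we get $\Psi_k'(\xi)=0$, a contradiction.

Consequently, the parameters of a multiple point of $D$ have the form $\zeta^i(1+\varpi^2y)$, with distinct non-squares $i\in\FF_{23}$ and one common $y\in\mathfrak o$. The corresponding value of $x$ is $x_i+\zeta^i\varpi y$, and for $j\in J$
\[
x-x_j\equiv(i-j)\Big(1+\varpi\,\frac{i+j-1}2+\varpi\,\frac y{i-j}\Big)\pmod{\varpi^2}.
\]
In $\FF_{23}$ we have $i^{11}=-1$, and therefore
\[
\prod_{j\in J}(i-j)=-2,\qquad\sum_{j\in J}j=0,\qquad\sum_{j\in J}\frac1{i-j}=\frac{11\,i^{10}}{i^{11}-1}=\frac{11}{2i}.
\]
Taking the product over $j\in J$ we find
\[
\hat A(x)\equiv-2-11\,\varpi\,\Big(i-1+\frac yi\Big)\pmod{\varpi^2}.
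\]
The left-hand side is determined by the $u$-coordinate of the multiple point. So $i+\bar y/i\in\FF_{23}$ is the same for all its parameters, which leaves at most two values of $i$. This proves (3).
\end{proof}

\begin{proposition}\label{prop:explicit}
Let $n=23$ and $\alpha=\sum_{j\in J}t^j$. The form $F=w^{42}(uv+w^2)^2\Delta^{23}\ell^{23}$ of Example \ref{ex:main} has type $(\alpha,3)$ and is $69$-admissible.
\end{proposition}

\begin{proof}
Let $\Gamma=\{u=A(\xi),\ v=B(\xi)\}\subset S$. The zero scheme of $u-A(\xi)$ on $S$ has the coordinate ring $\C[\xi,v]/\big(A(\xi)(v-B(\xi))\big)$. Thus
\[
\Div(u-A(\xi))=\Gamma+\sum_{j\in J}E_j .
\]
The translates of $\Gamma$ are distinct because $\Psi_k\ne0$. So $\Gamma$ has type $\alpha$. The degree of $F$ is $42+4+13\cdot23=345=5\cdot69$. The other conditions of Definition \ref{def:type} hold, with $r=0$, by the choice of $\ell$ and of the exponents.

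By Lemma \ref{lem:nodal} the reduced curve $F=0$ has normal crossings outside the two points described there in (1) and (2). Its components have the multiplicities $42$, $2$, $23$, $23$. The first point is resolved by $23$ blow-ups, and the $k$-th exceptional curve has multiplicity $(2+23)k=25k$. The second point is resolved by $12$ blow-ups, the first of which separates $Q$ from $D$ and $L_\infty$. Here the $k$-th exceptional curve has multiplicity
\[
(42+23)k+2\equiv2-4k\pmod{69}.
\]
None of these numbers is divisible by $69$.
\end{proof}

\section{Conclusions and applications to topological types}\label{sec:conclusion}

\subsection{Non-reversible monodromy}

We can now prove the first two theorems announced in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be the polynomial \eqref{eq:example} and $K=\Q(\sqrt{-23})\subset\Q(\zeta_{23})$. By Proposition \ref{prop:explicit}, Theorem \ref{thm:formula} applies with $n=23$, $p=3$ and $a_Q=2$. As $2$ is a square modulo $23$, the evaluation of the quadratic Gauss sum gives
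\[
\alpha(\zeta_{23}^2)=\sum_{j\in J}\zeta_{23}^j=\frac{-1+\sqrt{-23}}2\eqqcolon\eta,\qquad\eta^2+\eta+6=0 .
\]
The ideal $\mathfrak q=(3,\eta)$ of the ring of integers $\Z[\eta]$ of $K$ has norm $3$. It is not principal, because $x^2-xy+6y^2=3$ has no integer solution. The class number of $K$ is $3$, so $[\mathfrak q]$ has order $3$ and $[\bar{\mathfrak q}]=[\mathfrak q]^{-1}\ne[\mathfrak q]$. Since $[\Q(\zeta_{23}):K]=11$, Theorem \ref{thm:formula} yields
\[
\Nm_{\Q(\zeta_{69})/K}\st_{69}(f)=\Nm_{\Q(\zeta_{23})/K}[\mathfrak q\,\OO_{23}]^{-1}=[\mathfrak q]^{-11}=[\mathfrak q].
\]
The norm commutes with complex conjugation. Hence $\st_{69}(f)\ne\overline{\st_{69}(f)}$, and $h_f$ is not reversible by Lemma \ref{lem:conjugate}. By Lemma \ref{lem:stable} the same holds for $f+z_4^2+\cdots+z_N^2$. A diffeomorphism of the Milnor fibre which conjugates the geometric monodromy to its inverse, even up to homotopy, would reverse the integral monodromy. So there is no such diffeomorphism.
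\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realisation}]
Every ideal class contains infinitely many prime ideals. Choose a prime ideal $\mathfrak p$ in the class $\mathfrak c^{-1}$ which lies over a prime $p\nmid n$. As $\OO_n$ is a Dedekind domain, $\mathfrak p=(p,\alpha(\zeta_n))$ for some $\alpha$. Take $F$ from Proposition \ref{prop:existence} and a transversal form $G$ of degree $\deg F+1$ over $\overline\Q$, and put $f=F+G$.

Let $\tau(\zeta_n)=\zeta_n^k$. Then $\tau$ preserves $S$, $Q$ and $L_\infty$, and it sends $E_j$ to $E_{kj}$. So it sends a curve of type $\alpha(t)$ to a curve of type $\alpha(t^k)$. All other conditions in Definitions \ref{def:transversal}, \ref{def:admissible} and \ref{def:type} are algebraic and are preserved by $\tau$. By Theorem \ref{thm:formula} the norm of $\st_{np}(f^\tau)$ is
\[
[(p,\alpha(\zeta_n^k))]^{-1}=[\tau\mathfrak p]^{-1}=\tau(\mathfrak c).\qedhere
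\]
\end{proof}

\begin{remark}
Our tangent cones are not reduced. We do not decide whether there is a superisolated singularity with non-reversible monodromy, nor do we treat the particular singularity built from nine lines which is suggested as a test case in \cite{ACampo}.
\end{remark}

\subsection{Newton nondegenerate models}

Let $\mu(g)$ and $\nu(g)$ denote the Milnor number and the Newton number of a singularity $g$. If the Newton diagram does not meet all coordinate axes, $\nu(g)$ means $\sup_k\nu(g+\sum_iz_i^k)$. We need only the following facts \cite{Kouchnirenko}, which are reviewed in \cite{Stevens}. The number $\nu(g)$ depends only on the support of $g$, the inequality $\mu(g)\ge\nu(g)$ always holds, and equality holds if $g$ is Newton nondegenerate.

\begin{lemma}\label{lem:newton}
If a singularity $g$ has real coefficients or satisfies $\mu(g)=\nu(g)$, then $h_g$ is reversible.
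\end{lemma}

\begin{proof}
Let $\bar g$ be obtained from $g$ by conjugating the coefficients. Complex conjugation of $\C^N$ maps the Milnor fibration of $g$ to that of $\bar g$ and reverses the base circle. So $(H_{\bar g},h_{\bar g})\cong(H_g,h_g^{-1})$. This settles the first case.

Now let $\mu(g)=\nu(g)=k$, and consider $g_s=(1-s)g+s\bar g$ for $s\in\C$. Outside a countable set of parameters, $g_s$ has the same support as $g$, and then $\mu(g_s)\ge k$. Let $\mathfrak m$ be the maximal ideal of $\C\{z_1,\ldots,z_N\}$. By Nakayama's lemma, $\mu(g_s)\le k$ holds if and only if the sum of $\mathfrak m^{k+1}$ and the Jacobian ideal of $g_s$ has codimension at most $k$. This is a Zariski open condition on $s$, and it holds at $s=0$. Thus $\mu(g_s)=k$ outside a countable set which contains neither $0$ nor $1$. Join $0$ to $1$ by a circular arc avoiding this set.

In a smooth family with constant Milnor number the fibre homotopy type of the Milnor fibration is constant, in every dimension \cite{LeRamanujam}. Therefore $(H_g,h_g)\cong(H_{\bar g},h_{\bar g})\cong(H_g,h_g^{-1})$.
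\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:newton}]
The monodromy of \eqref{eq:example} is not reversible. By Lemma \ref{lem:topological}, neither is $h_g$. The theorem now follows from Lemma \ref{lem:newton}.
\end{proof}

\subsection{Galois conjugate singularities}

Theorem \ref{thm:realisation} gives a local counterpart of Serre's example \cite{Serre}, with arbitrarily many topological types which remain distinct after stabilisation.

\begin{corollary}
For every $r\geq1$ there exists a singularity $f\in\overline\Q[u,v,w]$ with at least $2^{r-1}$ Galois conjugates no two of which are stably topologically equivalent.
\end{corollary}

\begin{proof}
Choose distinct primes $n_1,\ldots,n_r>7$ congruent to $7$ modulo $8$. Put $n=n_1\cdots n_r$ and $K_i=\Q(\sqrt{-n_i})\subset\Q(\zeta_n)$. The class group $\Cl(K_i)$ has odd order by genus theory. It is nontrivial, because $2$ splits in $K_i$ and is not the norm of an integer of $K_i$.

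The norm $\Cl(\OO_n)\to\Cl(K_i)$ is onto. Indeed, by class field theory its cokernel is the Galois group of the maximal unramified extension of $K_i$ inside $\Q(\zeta_n)$. Complex conjugation acts on this group of odd order both by inversion and trivially, so the group is trivial.

The group $\Gal(\Q(\zeta_n)/\Q)$ acts on $\bigoplus_i\Cl(K_i)$ by inverting the summands independently of each other. As the summands have odd order, an invariant subgroup is the direct sum of its projections. It follows that $\Cl(\OO_n)\to\bigoplus_i\Cl(K_i)$ is onto. Choose $\mathfrak c\in\Cl(\OO_n)$ such that all its $r$ norms are nontrivial. Then the Galois orbit of $\mathfrak c$ has at least $2^r$ elements.

Let $f$ be the singularity which Theorem \ref{thm:realisation} provides for $\mathfrak c$. If $f^\tau$ and $f^{\tau'}$ are stably topologically equivalent, then $\tau'(\mathfrak c)$ equals $\tau(\mathfrak c)$ or its complex conjugate, by Lemmas \ref{lem:conjugate} and \ref{lem:topological}. This proves the claim.
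\end{proof}

\end{document}
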